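# Landweber's theorems for compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Landweber exact functor theorem for every compact Lie group $G$. It gives a necessary and sufficient criterion for all coefficient modules that satisfy the splitting principle, a condition that is automatic for abelian $G$. A second exact functor theorem, without this condition, treats coefficients extended from $MU_*$. The main tool is an equivariant Landweber filtration and finiteness theorem. We deduce that, for every compact Lie group, $MU^*(BG)$ is finitely presented over the power series ring on the Chern classes of a faithful representation, the augmentation ideal of $MU_G^*$ is finitely generated, and the Atiyah–Segal completion theorem holds for $MU_G$ without derived functors.

## 1. Introduction

Let $L=MU_*$ and $I_{p,h}=(v_0,\dots,v_{h-1})$, where $v_0=p$. An $L$-module $M$ is *Landweber exact* if $v_h$ acts injectively on $M/I_{p,h}M$ for all primes $p$ and all $h\ge0$.

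For a compact Lie group $G$, let $MU_G$ be tom Dieck's homotopical bordism spectrum, and put
$$R_G=\pi_*^GMU_G,\qquad \Phi_G=\pi_*\Phi^GMU_G .$$
Call an $R_G$-module $M$ *exact* if $X\mapsto M\otimes_{R_G}MU^G_*(X)$ is a homology theory on genuine $G$-spectra.

### Previous results

For abelian $G$, Hausmann [Ha] identified $R_G$ with the equivariant Lazard ring, and Hausmann–Meier [HM] classified its invariant prime ideals. Wisdom [W] studied examples of exact theories and raised the problem of finding an algebraic criterion. He also conjectured that $MU_G\wedge_{MU}E$ is Landweber exact whenever $E$ is. Li [Li] recently proved a necessary and sufficient criterion, and this conjecture, for abelian $G$.

For nonabelian $G$ the ring $R_G$ is largely unknown, and it need not be even and flat over $L$ [K]. Equivariant $K$-theory is exact by the Conner–Floyd theorems of Okonek [O] and Costenoble [Cos], but I know of no general criterion.

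The completion theorem for $MU_G$ is due to Löffler [Lö] and Comezaña–May [CM] for abelian groups. Schwede [S2] proved it for the coefficient rings of products of unitary groups. For general groups, Greenlees–May [GM] and La Vecchia [LV] proved a derived version, using "sufficiently large" finitely generated subideals of the augmentation ideal. S. Kriz [K] proved an underived completion theorem for certain complex cobordism modules.

### Results

Choose an embedding $G\le U=U(n)$. Let $T\le U$ be the diagonal torus and $Y=U/T$ the flag manifold. Since $Y$ is a closed complex $G$-manifold, there is an integration map $\int\colon MU_G^*(Y)\to R_G$. A *Gram determinant* is an element
$$\delta=\det\Big(\int z_iz_j\Big)\in R_G,$$
where $z_1,\dots,z_{n!}\in MU_G^*(Y)$ are homogeneous of even degree.

**Definition.** An $R_G$-module is *split* if it is a module over a graded-commutative $R_G$-algebra $k$ in which the Gram determinants generate the unit ideal.

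This condition expresses the splitting principle. For evenly graded $k$, Lemma 4.1 shows that it holds exactly when $k\otimes_{R_G}MU_G^*(Y)$ is locally free on $n!$ even generators with perfect intersection form. If $G$ is abelian, every module is split, by the Schubert decomposition and Poincaré duality. For every $G$, the coefficients of $K$-theory and of the Borel theory of any $MU$-module are split (§6).

**Theorem A.** *Let $G$ be a compact Lie group and $M$ a split $R_G$-module. Then $M$ is exact if and only if, for every closed abelian subgroup $A\le G$:*

1. *$\operatorname{Tor}_i^{R_G}(M,\Phi_A)=0$ for all $i>0$;*
2. *the $L$-module $M\otimes_{R_G}\Phi_A$ is Landweber exact.*

For abelian $G$ this is a form of Li's theorem. For nonabelian $G$ the equivalence is false without the splitting hypothesis (Remark 5.4). The theorem can be used without knowing $R_G$: Proposition 6.1 produces exact theories for all $G\le U(n)$ from modules over a ring defined purely in terms of equivariant formal group laws.

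**Theorem B.** *Let $G$ be a compact Lie group and $M$ an $L$-module. Then $MU^G_*(-)\otimes_LM$ is a homology theory if and only if $M$ is Landweber exact. If $E$ is an $MU$-module spectrum with $E_*$ Landweber exact, then*
$$(MU_G\wedge_{MU}E)^G_*(X)\cong MU^G_*(X)\otimes_LE_* .$$

Thus Wisdom's conjecture holds for all compact Lie groups.

Theorem A rests on a finiteness theorem for abelian groups. For $H\le A$ abelian, let $\mathfrak p(H,p,h)$ be the kernel of $R_A\to\Phi_H/I_{p,h}\Phi_H$. Allowing $h=\infty$, these are all the invariant primes [HM]. For a representation $V$, let $\omega_V=\widetilde{MU}{}^A_*(S^V)$. Finiteness conditions on comodules always refer to the underlying modules.

**Theorem C.** *Let $A$ be an abelian compact Lie group, and consider comodules over $MU^A_*MU_A$.*

1. *A finitely generated subcomodule of a finitely presented comodule is finitely presented. For every finite $A$-spectrum $X$, the module $MU^A_*(X)$ is finitely presented.*
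2. *Every finitely presented comodule has a finite filtration by subcomodules with quotients of the form $\Sigma^d\omega_V^{-1}\otimes R_A/\mathfrak p(H,p,h)$, where $h<\infty$.*

**Theorem D.** *Let $G\le U(n)$ be a compact Lie group, $X$ a finite $G$-CW complex, $X_{hG}=EG\times_GX$, and $I_G=\ker(R_G\to L)$.*

1. *For every $MU$-module spectrum $E$ with $E_*$ Landweber exact,*
$$E^*(X_{hG})\cong E^*(BG)\otimes_{R_G}MU_G^*(X).$$
2. *$MU^*(X_{hG})$ is a finitely presented module over $MU^*[[c_1,\dots,c_n]]$.*
3. *The ideal $I_G$ is finitely generated, and $MU_G^*(X)^\wedge_{I_G}\cong MU^*(X_{hG})$.*

In particular, the ring $MU^*(BG)\widehat\otimes_{MU^*}\mathbb Z$, which is the target of Totaro's refined cycle map [T], is finite over $\mathbb Z[c_1,\dots,c_n]$.

To my knowledge, Theorems A and B are new for nonabelian groups, and Theorems C and D are new in the stated generality. I do not characterize all non-split exact modules.

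## 2. Conventions and quoted results

Rings are graded-commutative, modules are graded, and ideals and elements are homogeneous. Limits and power series are formed degreewise. Subgroups are closed, so they satisfy the descending chain condition. Representations are complex. Finite $G$-spectra are the compact ones, and $DX$ denotes the dual of $X$.

We use the following known facts.

**(F1)** [tD, Si, S1] The spectra $MU_G$ underlie a commutative global ring spectrum and have multiplicative Thom classes for equivariant complex bundles. The ring $\Phi_G$ is obtained from $R_G$ by inverting the Euler classes $e_V$ with $V^G=0$. It is a polynomial ring over $L$ on even generators, with some generators inverted.

It follows that odd elements $x\in R_G$ are nilpotent, since all geometric fixed points of $MU_G[x^{-2}]$ vanish.

**(F2)** [Com, Ha, HM] For abelian $A$, the ring $R_A$ is even and free over $L$. For a character $\lambda$, restriction induces $R_A/e_\lambda\cong R_{\ker\lambda}$. If $\lambda$ has infinite order, $e_\lambda$ is a non-zero-divisor.

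**(F3)** [CGK; W, §4.1] For abelian $A$, the spectrum $MU_A$ is a filtered homotopy colimit of finite $A$-spectra $Z$ such that $MU_A\wedge Z$ is a finite free $MU_A$-module.

**(F4)** [S2, Theorems 1.4 and 2.2] There are Chern classes $c_1,\dots,c_n\in R_{U(n)}$. They satisfy the Whitney formula, are compatible with restriction to $U(n-1)$, and lift the Conner–Floyd classes. The class $c_n$ is the Euler class. They generate the augmentation ideal $I$, and $R_{U(n)}/I^j\cong L[[c_1,\dots,c_n]]/(c_1,\dots,c_n)^j$.

**(F5)** [L2, L3] Put $W=MU_*MU$. The ring $L$ is coherent, $I_{p,h}$ is invariant, and $v_h$ is primitive modulo $I_{p,h}$. A finitely presented $W$-comodule has a finite filtration whose quotients are shifts of modules $L/I_{p,h}$ with $h<\infty$. If $M$ is Landweber exact, then $M\otimes_LW$ is flat over $L$ through the other unit.

We also use an elementary fact about the series $[m](x)$, for $m\ge1$.

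**(F6)** Its lowest nonzero coefficient modulo $I_{p,h}$ is $m$ if $h=0$, and a unit times a power of $v_h$ if $h>0$.

### Cooperations

Let $\mathcal B=MU_G[\delta^{-1}]$ for an even element $\delta$, possibly $1$. Put $\Lambda=R_G[\delta^{-1}]$ and $\Psi_H=\Phi_H[\delta^{-1}]$ for $H\le G$.

Call a $\mathcal B$-module $Q$ *flat* if $\pi_*^GQ$ is flat over $\Lambda$ and
$$\pi^G_*Q\otimes_\Lambda\pi^G_*N\longrightarrow\pi^G_*(Q\wedge_{\mathcal B}N)$$
is an isomorphism for all $\mathcal B$-modules $N$. Finite free modules are flat. Flat modules are closed under retracts and filtered homotopy colimits.

Suppose that $\mathcal B\wedge\mathcal B$ is flat, and put $\Gamma=\pi^G_*(\mathcal B\wedge\mathcal B)$. Then $(\Lambda,\Gamma)$ is a flat Hopf algebroid receiving a map from $(L,W)$, and $\mathcal B^G_*(-)$ takes values in left comodules. For every $\mathcal B$-module $N$,
$$\mathcal B^G_*(N)\cong\Gamma\otimes_\Lambda\pi_*^GN. \tag{2.1}$$

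Let $X_H=F_H(G_+,\widetilde E\mathcal P)$, where $\mathcal P$ is the family of proper subgroups of $H$. Then $\pi^G_*(Z\wedge X_H)=\pi_*\Phi^HZ$ for every $G$-spectrum $Z$. Hence $\Psi_H=\mathcal B_*^G(X_H)$ is a comodule. Since $\Psi_H$ is flat over $L$,
$$\Gamma\otimes_\Lambda\Psi_H\cong\pi_*(\Phi^H\mathcal B\wedge\Phi^H\mathcal B)\cong\Psi_H\otimes_LW\otimes_L\Psi_H. \tag{2.2}$$
In particular, each $I_{p,h}\Psi_H$ is a subcomodule of $\Psi_H$.

## 3. The filtration theorem

Let $A$ be abelian, $R=R_A$ and $\Phi=\Phi_A$. By (F3), the preceding discussion applies to $\mathcal B=MU_A$. In this section an *Euler class* is a class $e=e_V$ with $V^A=0$.

**Twists.** The comodule $\omega_V$ is invertible, and is free of rank one as a module. We call $\Sigma^d\omega_V^{\pm1}\otimes N$ a *twist* of $N$. The inclusion $S^0\to S^V$ induces a comodule map $N\to\omega_V\otimes N$, which is multiplication by $e_V$ on underlying modules. So $eN$, $N/eN$ and $N[e]=\{x:ex=0\}$ are comodules.

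**Subgroups.** For $H\le A$, the comodule $R_H=MU^A_*(D(A/H_+))$ is the quotient of $R$ by a finitely generated ideal, by (F2). By (2.1), $MU_*^HMU_H=\Gamma\otimes_RR_H$. Thus comodules for $H$ are the comodules for $A$ killed by this ideal. They are finitely presented over $R_H$ if and only if they are so over $R$.

**Localization.** Put $\Phi N=\Phi\otimes_RN=\operatorname{colim}_{V^A=0}\omega_V\otimes N$. By (2.2) and faithfully flat descent along $L\to\Phi$ [Ho1], the functor $\Phi\otimes_L-$ is an equivalence from $W$-comodules to $\Gamma$-comodules on which the Euler classes act invertibly. Finite generation and finite presentation over $L$ correspond to the same properties over $\Phi$.

Call a comodule *coherent* if it is finitely generated and all its finitely generated subcomodules are finitely presented. By the usual argument for modules, coherent comodules are closed under kernels, cokernels and extensions. They are also closed under twists and under passage to finitely generated subcomodules.

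### Proof of Theorem C

We may assume the theorem for all proper subgroups of $A$. Call a comodule $N$ *tame* if $N[e]$ and $N/eN$ are coherent for every Euler class $e$.

**Step 1. If $N_0$ is a finitely presented $W$-comodule, then $R\otimes_LN_0$ is tame.**

Suppose $V^A=0$. The unit sphere $S(V)$ is a finite complex with proper isotropy groups. For proper $H$ the comodule $R_H$ is coherent, so $MU_A^*(S(V))$ is coherent by induction over cells. The cofibre sequence $S^{-V}\to S^0\to D(S(V)_+)$ gives an exact sequence
$$0\to R/e_V\to MU_A^*(S(V))\to\Sigma\omega_V^{-1}\otimes R[e_V]\to0 .$$
The left term is cyclic, hence coherent. So the right term is coherent too, and $R$ is tame.

By the snake lemma, if two terms of a short exact sequence are tame, so is the third. Apply the exact functor $R\otimes_L-$ to
$$0\to\Sigma^{|v_h|}L/I_{p,h}\xrightarrow{v_h}L/I_{p,h}\to L/I_{p,h+1}\to0 .$$
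By induction on $h$, every $R/I_{p,h}R$ is tame. The filtration in (F5) now gives the claim.

**Step 2. The comodule $R$ is coherent.**

Let $J\subset R$ be a finitely generated subcomodule. Then $\Phi J=J_0\Phi$ for a finitely generated invariant ideal $J_0\subset L$. Put $J'=J_0R\cong R\otimes_LJ_0$. It is finitely presented because $L$ is coherent. By Step 1, both $J'$ and $R/J'$ are tame.

The ideals $J$ and $J'$ are finitely generated and have the same localization. So there is an Euler class $e$ with $eJ\subset J'$ and $eJ'\subset J$. Put $J''=\{r\in R:er\in J'\}$. Then
$$eJ'\subset J\subset J''.$$
The comodule $J''/eJ'$ is an extension of $(R/J')[e]$ by $J'/eJ'$, so it is coherent. Hence its finitely generated subcomodule $J/eJ'$ is finitely presented. The module $eJ'$ is a shift of $J'/J'[e]$, so it is finitely presented as well. Therefore $J$ is finitely presented.

**Step 3. Proof of part 1.**

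The finite spectra with coherent homology form a thick subcategory. It contains every $D(A/H_+)$, by Step 2 for $H=A$ and by induction otherwise. So it contains all finite spectra.

By (F3), $\Gamma$ is a filtered colimit of dualizable comodules $MU^A_*(Z)$. Their duals $MU^A_*(DZ)$ therefore generate the category of comodules [Ho2, §1.4]. Thus a finitely presented comodule is a quotient of a coherent comodule by a finitely generated subcomodule, and is coherent.

**Step 4. For $h<\infty$, the ideal $\mathfrak p(A,p,h)$ is finitely generated.**

Let $Q=R/I_{p,h}R$. We must show that the ideal of elements of $Q$ killed by some Euler class is finitely generated. Since $Q$ is tame, it suffices to find one Euler class that kills all of them.

Put $Q'=Q[v_h^{-1}]$ if $h>0$, and $Q'=Q\otimes\mathbb Q$ if $h=0$. Then $Q\subset Q'$ because $R$ is free over $L$. If $\lambda$ has infinite order, then $e_\lambda$ is injective on $Q$, because it is injective on $R$ with $L$-flat cokernel.

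Now let $\lambda$ have finite order $m>1$. Let $\tau$ be the standard character of $U(1)$, and put $x=e_\tau$. By (F2), $R_{U(1)}/x^j=L[x]/x^j$ for all $j$, and $e_{\tau^m}$ maps to $[m](x)$ in this ring. Pull back along $\lambda$ and use $e_{\lambda^m}=0$. By (F6), there is $j(\lambda)\ge1$ with
$$e_\lambda^{j(\lambda)}Q'=e_\lambda^{j(\lambda)+1}Q'.$$
Let $e=\prod e_\lambda^{j(\lambda)}$, the product over the finitely many nontrivial characters of finite order. Then $eQ'=e^sQ'$ for all $s\ge1$. An element of $Q$ killed by some Euler class is killed by a power of $e$, and hence by $e$.

**Step 5. Proof of part 2.**

Let $N$ be finitely presented and write $\Phi N=\Phi\otimes_LN_0$. We induct on the length of a filtration of $N_0$ as in (F5).

If $N_0=0$, then $N$ is killed by a product $e_{\lambda_1}\cdots e_{\lambda_s}$ with all $\lambda_i\ne1$. Filter $N$ by the subcomodules $e_{\lambda_1}\cdots e_{\lambda_i}N$. By part 1, the quotients are finitely presented comodules for proper subgroups. Every representation of a subgroup extends to $A$, so the theorem for proper subgroups applies.

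Otherwise, the first step of the filtration of $N_0$ gives an injection of comodules
$$\Sigma^dR/\mathfrak p(A,p,h)\longrightarrow\Phi N=\operatorname{colim}\omega_V\otimes N .$$
The source is finitely presented by Step 4. So the map factors through some $\omega_V\otimes N$, necessarily injectively. Untwisting gives a subcomodule of $N$ of the required form. The quotient is finitely presented and its localization has a shorter filtration. ∎

## 4. The splitting principle

Let $G\le U$ be arbitrary. Fix a Gram determinant $\delta=\det(\int z_iz_j)$, and use the notation $\mathcal B,\Lambda,\Psi_H$ of §2.

**Lemma 4.1.** *The $\mathcal B$-module $\mathcal B\wedge DY_+$ is free on $z_1,\dots,z_{n!}$. Moreover, $\Psi_H=0$ for nonabelian $H$.*

*Proof.* The $z_i$ define a map $f\colon F\to\mathcal B\wedge DY_+$ from a free module of rank $n!$. Its composite with the map $(\int z_j\cdot-)_j$ to another free module is the Gram matrix, which is invertible. So $f$ has a left inverse.

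Apply $\pi_*\Phi^H$. The target becomes $(\Phi^H\mathcal B)^*(Y^H)$. If $H$ is nonabelian, then $Y^H=\emptyset$. The target vanishes, so its retract $\pi_*\Phi^HF$ vanishes, and $\Psi_H=0$.

If $H$ is abelian, write $\mathbb C^n=\bigoplus V_\lambda$ for the isotypic decomposition, with $\dim V_\lambda=n_\lambda$. Then $Y^H$ consists of $n!/\prod n_\lambda!$ copies of the product of the flag manifolds of the $V_\lambda$. It has $n!$ cells, all of even dimension. So $\pi_*\Phi^Hf$ is a split injection between free $\Psi_H$-modules of the same finite rank, and is an isomorphism.

Geometric fixed points jointly detect equivalences, so $f$ is an equivalence. ∎

**Lemma 4.2.** *The $\mathcal B$-module $\mathcal B\wedge\mathcal B$ is flat.*

*Proof.* The $U$-spectrum $MU_U\wedge DY_+\wedge MU_U$ is coinduced from $MU_T\wedge MU_T$. Coinduction preserves homotopy colimits, by the Wirthmüller isomorphism. By (F3), this spectrum is therefore a filtered homotopy colimit of finite sums of shifts of the $MU_U$-module $MU_U\wedge DY_+$.

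Restrict to $G$ and invert $\delta$ in the first factor. By Lemma 4.1, $\mathcal B\wedge DY_+\wedge MU_G$ is flat and has a shift of $\mathcal B\wedge MU_G$ as a retract. Finally, $\mathcal B\wedge\mathcal B$ is a telescope of shifts of $\mathcal B\wedge MU_G$. ∎

**Proposition 4.3.** *For every finite $G$-spectrum $X$, the $\Lambda$-module $MU_G^*(X)[\delta^{-1}]$ is finitely presented.*

*Proof.* The ring $C=MU_G^*(Y)$ is an algebra over $MU_U^*(Y)=R_T$. The induction isomorphisms give
$$N:=MU_G^*(X\wedge Y_+)\cong MU_U^*\big((U_+\wedge_GX)\wedge Y_+\big)\cong MU_T^*(U_+\wedge_GX).$$
The $T$-spectrum $U_+\wedge_GX$ is finite. By Theorem C, $N$ is finitely presented over $R_T$. Taking $X=S^0$ shows the same for $C$. So there is a surjection onto $N$ from a finite free $C$-module, and its kernel is finitely generated over $R_T$. Hence $N$ is finitely presented over $C$.

By Lemma 4.1, $C[\delta^{-1}]$ is finite free over $\Lambda$, so $N[\delta^{-1}]$ is finitely presented over $\Lambda$. By the same lemma, it is a sum of $n!$ shifts of $MU_G^*(X)[\delta^{-1}]$. ∎

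## 5. The exact functor theorem

Keep the notation of §4. For a $\Lambda$-module $M$, regard $P=M\otimes_\Lambda\Gamma$ as a $\Lambda$-module through the right unit. The first lemma is formal; compare [HS, Lemma 2.2] and [Li, §3].

**Lemma 5.1.** *The following are equivalent:*

1. *$M$ is exact.*
2. *$P$ is flat.*
3. *$\operatorname{Tor}^\Lambda_{>0}(M,N)=0$ for every comodule $N$.*

*Proof.* Assume (1), and let $J\subset\Lambda$ be an ideal. Choose a fibre sequence $K\to F\to\mathcal B$ of $\mathcal B$-modules such that $F$ is free and $\pi^G_*F\to\Lambda$ has image $J$. By (2.1) and (1), the sequence
$$P\otimes_\Lambda\pi_*^GK\to P\otimes_\Lambda\pi_*^GF\to P$$
is exact. The cokernel of the first map is $P\otimes_\Lambda J$, so this module injects into $P$. This proves (2).

A comodule $N$ is a module retract of $\Gamma\otimes_\Lambda N$. Since $\Gamma$ is flat on both sides, $\operatorname{Tor}^\Lambda_i(M,\Gamma\otimes_\Lambda N)=\operatorname{Tor}^\Lambda_i(P,N)$. So (2) implies (3). Finally, (3) implies (1) because long exact homology sequences consist of comodule maps. ∎

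We now show that geometric fixed points detect flatness. Fix any $\Lambda$-module $P$. Call a $\Lambda$-module $N$ *acyclic* if $\operatorname{Tor}_{>0}^\Lambda(P,N)=0$. Acyclic modules are closed under extensions, retracts, filtered colimits and kernels of surjections.

Call a $\Lambda$-algebra *good* if all its modules are acyclic. Finite products of good algebras are good, and so are algebras over a good algebra. Filtering a module by products of ideals shows:
$$\text{if } J_1\cdots J_s=0\text{ in }C\text{ and every }C/J_i\text{ is good, then }C\text{ is good.}\tag{5.1}$$

The next lemma adapts the standard proof of Ferrand's theorem [F] on descent of flatness along finite injections.

**Lemma 5.2.** *Let $C\to C'$ be a map of $\Lambda$-algebras with nilpotent kernel. Suppose that $C'$ is a finite $C$-module and that its odd elements are nilpotent. If $C'$ is good, so is $C$.*

*Proof.* Choose finitely many module generators of $C'$. The odd ones generate a nilpotent ideal. Divide $C'$ by this ideal and replace $C$ by its image, as (5.1) allows. Now $C\subset C'$, and $C'$ is spanned over $C$ by finitely many even elements. These are integral over the even part of $C$. Adjoining them one at a time, we may assume that $C'=C[y]$, where $f(y)=0$ for a homogeneous monic polynomial $f$.

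Adjoin roots of $f$ to obtain a finite free extension $\widetilde C$ of $C$, with $1$ in a basis, over which $f(t)=\prod(t-\alpha_i)$. Then $\widetilde C\subset\widetilde C':=\widetilde C\otimes_CC'$. Put
$$J_i=\widetilde C\cap(y-\alpha_i)\widetilde C'.$$
We have $\prod J_i=0$. Each $\widetilde C/J_i\cong\widetilde C'/(y-\alpha_i)$ is a $C'$-algebra, hence good. So $\widetilde C$ is good by (5.1). Every $C$-module is a retract of a $\widetilde C$-module, so $C$ is good. ∎

**Proposition 5.3.** *If $\Psi_H$ is good for every $H\le G$, then $P$ is flat.*

*Proof.* Put $\Lambda_H=R_H[\delta^{-1}]=\mathcal B_G^*(G/H)$. By Proposition 4.3 it is a finite $\Lambda$-module. We show by induction on $H$ that $\Lambda_H$ is good. The case $H=G$ is the assertion.

Let $V\neq0$ be an $H$-representation with $V^H=0$. Give $S(V)$ a finite $H$-CW structure, with cells of types $H/K_1,\dots,H/K_s$. The $K_i$ are proper subgroups, and $e_V$ restricts to zero on each of them.

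Let $\mathfrak n$ be the kernel of $\Lambda_H\to\prod\Lambda_{K_i}$. By the cell filtration, a power of $\mathfrak n$ kills $\mathcal B_H^*(S(V))$. By the Gysin sequence, this ring contains $\Lambda_H/e_V$. Hence
$$\Lambda_H/e_V\longrightarrow\prod_i\Lambda_{K_i}$$
has nilpotent kernel. It is a finite map, and its target is good by induction. By (F1) and Lemma 5.2, $\Lambda_H/e_V$ is good.

Let $N$ be any $\Lambda_H$-module. The kernel and cokernel of the localization map $N\to\Psi_H\otimes_{\Lambda_H}N$ are filtered unions of modules killed by such classes $e_V$. So they are acyclic. The target is acyclic by hypothesis. Hence the image is acyclic, and so is $N$. ∎

### Proof of Theorem A

Let $M$ be a module over an algebra $k$ in which Gram determinants $\delta_1,\dots,\delta_s$ generate the unit ideal. Exactness and conditions (1) and (2) assert the vanishing of certain $k$-modules whose formation commutes with localization. So they can be checked on each $M[\delta_i^{-1}]$. We may therefore assume that $M$ is a $\Lambda$-module, and then
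$$\operatorname{Tor}^{R_G}_*(M,\Phi_H)=\operatorname{Tor}_*^\Lambda(M,\Psi_H).$$

Suppose that $M$ is exact. Lemma 5.1 gives $\operatorname{Tor}^\Lambda_{>0}(M,\Psi_A/I_{p,h})=0$ for all $h$. The case $h=0$ is condition (1). Tensoring $M$ with the exact sequences
$$0\to\Sigma^{|v_h|}\Psi_A/I_{p,h}\xrightarrow{v_h}\Psi_A/I_{p,h}\to\Psi_A/I_{p,h+1}\to0$$
gives condition (2).

Conversely, assume (1) and (2), and put $P=M\otimes_\Lambda\Gamma$. Let $A$ be abelian, $M_A=M\otimes_\Lambda\Psi_A$, and $N$ a $\Psi_A$-module. By (2.2) and condition (1),
$$P\otimes^{\mathbb L}_\Lambda N\simeq M\otimes_\Lambda^{\mathbb L}(\Psi_A\otimes_LW\otimes_LN)\simeq(M_A\otimes_LW)\otimes_L^{\mathbb L}N .$$
By condition (2) and (F5), this complex has no higher homology. So $\Psi_A$ is good. For nonabelian $H$ we have $\Psi_H=0$. By Proposition 5.3, $P$ is flat, and by Lemma 5.1, $M$ is exact. ∎

**Remark 5.4.** The splitting hypothesis cannot be omitted. Let $G=\Sigma_3$. Cofibre sequences of rational $G$-spectra split, so every $R_G\otimes\mathbb Q$-module is exact. The ring $R_G\otimes\mathbb Q$ has $(\Phi_{C_3}\otimes\mathbb Q)^{C_2}$ as a direct factor. Here $C_2$ interchanges the two infinite families of generators attached to the two nontrivial characters. The anti-invariant part of $\Phi_{C_3}\otimes\mathbb Q$ has generic rank one, but has infinite-dimensional fibre at a fixed point. So $\Phi_{C_3}\otimes\mathbb Q$ is not flat over $R_G$, and some exact module violates condition (1).

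## 6. Unitary groups and classifying spaces

Let $\tau_1,\dots,\tau_n$ be the standard characters of $T$, and let $x_i=e_{\tau_i}\in R_T=MU_U^*(Y)$. Let $\delta_0\in R_U$ be the Gram determinant of the $n!$ monomials
$$x^\alpha=x_1^{\alpha_1}\cdots x_n^{\alpha_n},\qquad 0\le\alpha_i\le n-i.$$
Nonequivariantly these form a basis of $MU^*(Y)$. By Poincaré duality, $\delta_0$ therefore has augmentation $\pm1\in L$. Its restriction to any $G\le U$ is a Gram determinant for $G$.

By (F1) and (F2), $R_T$ is a domain. The element $x_i-x_j$ restricts to zero on $\ker(\tau_i\tau_j^{-1})$, so we can define
$$u=\prod_{i\ne j}\frac{x_i-x_j}{e_{\tau_i\tau_j^{-1}}}\in R_T .$$

**Proposition 6.1.**

1. *Restriction is an isomorphism $R_U[\delta_0^{-1}]\cong(R_T[u^{-1}])^{\Sigma_n}$.*
2. *A module $M$ over this ring is exact for $U$ if and only if $M_T=M\otimes_{R_U}R_T$ is exact for $T$. In that case $M\otimes_{R_U}R_G$ is exact for every $G\le U$.*
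3. *Let $\mathcal E$ be an $MU_U[\delta_0^{-1}]$-module spectrum such that $\pi_*^T\mathcal E$ is exact for $T$. Then for all $G\le U$ and all $G$-spectra $X$,*
$$\pi_*^U\mathcal E\otimes_{R_U}MU^G_*(X)\cong\mathcal E^G_*(X).$$

Since $R_T$ is the equivariant Lazard ring [Ha], part 1 describes $R_U[\delta_0^{-1}]$ purely algebraically.

*Proof.* (1) We may assume $n\ge2$. Let $\epsilon$ be the Euler class of the tangent space of $Y$ at the standard flag. The localization formula [tD] gives $\operatorname{res}_T\int z=\sum_{w\in\Sigma_n}w(z/\epsilon)$ in $\Phi_T$. Use the classical identity
$$\det(wx^\alpha)_{w,\alpha}=\pm\prod_{i<j}(x_i-x_j)^{n!/2}.$$
It gives
$$\operatorname{res}_T\delta_0=\frac{\det(wx^\alpha)^2}{\prod_ww\epsilon}=\pm u^{n!/2}.$$

By Lemma 4.1, $R_T[u^{-1}]$ is free over $R_U[\delta_0^{-1}]$ on the $x^\alpha$. In particular restriction is injective, and its image consists of invariants. If $z=\sum a_\alpha x^\alpha$ is invariant, then
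$$(a_0-z)+\sum_{\alpha\ne0}a_\alpha\, wx^\alpha=0\quad\text{for all }w.$$
Since $\det(wx^\alpha)\ne0$, we get $z=a_0$.

(2) By the same freeness, $\operatorname{Tor}_*^{R_U}(M,\Phi_A)=\operatorname{Tor}_*^{R_T}(M_T,\Phi_A)$ for $A\le T$. Every abelian subgroup of $U$ is conjugate into $T$, so Theorem A gives the equivalence. The last assertion follows from $MU_*^G(X)=MU^U_*(F_G(U_+,X))$.

(3) Put $M=\pi_*^U\mathcal E$. Lemma 4.1 gives $M_T=\pi_*^T\mathcal E$. So for $G=T$ the natural comparison map is a map of homology theories, and is an isomorphism on $S^0$. The spectra on which it is an isomorphism form a localizing subcategory. By the Thom isomorphism, this subcategory is closed under smashing with each $S^\lambda$, and hence with each $S(\lambda)_+$. Every orbit $T/A$ is a product of circles $S(\lambda)$. This proves the case $G=T$.

For a $U$-spectrum $X$, the comparison map for its restriction to $T$ is the comparison map for $X\wedge DY_+$. By Lemma 4.1, this is a sum of $n!$ shifts of the map for $X$. This proves the case $G=U$. The general case follows by coinduction. ∎

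For example, in equivariant $K$-theory each factor of $u$ maps to a character up to sign. So $\delta_0$ maps to a unit, and $K_G^*$ is split for every $G$.

**Lemma 6.2.** *If $Q$ is a Landweber exact $L$-module and $m\ge1$, then $Q[[y]]$ is Landweber exact, and $[m](y)$ acts injectively on it with Landweber exact cokernel.*

*Proof.* Put $Q_h=Q/I_{p,h}Q$. Since $I_{p,h}$ is finitely generated, $Q[[y]]/I_{p,h}=Q_h[[y]]$. Suppressing shifts, we have exact sequences
$$0\to Q_h[[y]]\xrightarrow{v_h}Q_h[[y]]\to Q_{h+1}[[y]]\to0 .$$
By (F6), $[m](y)$ acts injectively on all three terms. The snake lemma shows that $v_h$ acts injectively on $Q_h[[y]]/[m](y)$. ∎

### Proof of Theorem D

**Parts 1 and 2.** The Borel spectrum $\mathcal E=F(EU_+,E)$ is a module over $F(EU_+,MU)\simeq F(EU_+,MU_U)$, and hence over $MU_U$. The class $\delta_0$ acts invertibly on its underlying spectrum. Since $\mathcal E$ is cofree, $\delta_0$ acts invertibly on $\mathcal E$.

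We check that $\pi_*^T\mathcal E=E^*(BT)$ is exact for $T$. Given $A\le T$, choose a basis $\mu_1,\dots,\mu_n$ of the character group with
$$A=\bigcap_{i\le s}\ker\mu_i^{m_i},\qquad m_i\ge1.$$
By (F2), the Euler classes of the $\mu_i^{m_i}$ form a regular sequence in $R_T$ with quotient $R_A$. On $E^*(BT)=E^*[[y_1,\dots,y_n]]$, where $y_i=e_{\mu_i}$, they act as $[m_i](y_i)$.

By repeated use of Lemma 6.2, this sequence is regular on $E^*(BT)$ with Landweber exact quotient. So $\operatorname{Tor}^{R_T}_{>0}(E^*(BT),R_A)=0$, and $E^*(BT)\otimes_{R_T}R_A$ is Landweber exact. Both properties survive localization from $R_A$ to $\Phi_A$, so Theorem A applies.

Proposition 6.1(3), applied to $DX_+$, now gives
$$E^*(X_{hG})\cong E^*[[c_1,\dots,c_n]]\otimes_{R_U}MU_G^*(X).\tag{6.1}$$
Comparing with the case where $X$ is a point proves part 1.

By Proposition 4.3 for the group $U$, the module $MU_G^*(X)[\delta_0^{-1}]=MU_U^*(U\times_GX)[\delta_0^{-1}]$ is finitely presented over $R_U[\delta_0^{-1}]$. So (6.1) with $E=MU$ proves part 2.

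**Part 3: the augmentation ideal.** Let $I=(c_1,\dots,c_n)\subset R_U$. We have $\delta_0\equiv\pm1$ modulo $I$, and $R_G[\delta_0^{-1}]$ is finite over $R_U[\delta_0^{-1}]$. Hence $R_G/IR_G$ is a finitely generated $L$-module. So is its summand $I_G/IR_G$. Therefore $I_G$ is a finitely generated ideal.

We claim that a power of $I_G$ lies in $IR_G$. Since $I_G$ is finitely generated, it suffices to show that every prime $\mathfrak q\supset IR_G$ contains $I_G$. Note that $\delta_0\notin\mathfrak q$. By Proposition 4.3, the modules
$$N_j=MU_G^*(U/U(j))_{\mathfrak q},\qquad 0\le j\le n,$$
are finitely generated over $(R_G)_{\mathfrak q}$. Also $N_n\ne0$.

The map $U/U(j-1)\to U/U(j)$ is a sphere bundle whose Euler class is the image of $c_j$, by (F4). So $N_j/c_jN_j$ injects into $N_{j-1}$. Nakayama's lemma gives $N_0\ne0$. But $U$ is a finite free $G$-complex, so a power of $I_G$ kills $MU_G^*(U)$. Thus $I_G\subset\mathfrak q$, as claimed.

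**Part 3: completion.** By the claim, we may complete at $I$ instead of $I_G$. Put $N=MU_G^*(X)$ and $N'=MU^*(X_{hG})$. By (6.1) and (F4), $N/I^jN\cong N'/I^jN'$ for all $j$. Since $N'$ is finitely generated over the complete ring $L[[c_1,\dots,c_n]]$, the map
$$N'\longrightarrow\lim_jN'/I^jN'$$
is surjective. Elements of $I^jN'$ have skeletal filtration at least $j$. It remains to show that the skeletal filtration of $N'$ is Hausdorff. We follow the method of [L1].

Apply (6.1) to $E=H\mathbb Q$. The image of $R_U$ spans $\mathbb Q[c_1,\dots,c_n]$ over $\mathbb Q$. Hence the image of $N$, and so of $N'$, spans $H^*(X_{hG};\mathbb Q)$. In the Atiyah–Hirzebruch spectral sequence for $N'$, the permanent cycles therefore have finite index in each finitely generated group
$$E_2^{s,t}=H^s(X_{hG};\mathbb Z)\otimes MU^t .$$
So only finitely many nonzero differentials leave each position. The conditionally convergent spectral sequence then converges strongly, and the filtration is Hausdorff. ∎

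## 7. Coefficients extended from $MU_*$

We prove Theorem B. Without the splitting principle we have no flat Hopf algebroid. We replace it by truncated Landweber–Novikov operations with denominators.

Write $L=\mathbb Z[a_1,a_2,\dots]$ and $W=L[b_1,b_2,\dots]$, with $|a_i|=|b_i|=2i$. Choose the $b_i$ so that $\eta_R$ is the total Landweber–Novikov operation. Fix $k$, and put
$$L_k=\mathbb Z[a_1,\dots,a_k],\qquad W_k=L_k[b_1,\dots,b_k].$$
The difference $\eta_R(a_i)-a_i$ is a polynomial in the $a_j$ with $j<i$ and the $b_j$ with $j\le i$. Hence
$$W_k=\eta_R(L_k)[b_1,\dots,b_k],\qquad W=\eta_R(L)[b_1,b_2,\dots].\tag{7.1}$$

**Lemma 7.1.** *If $M$ is Landweber exact, then $F_k=W_k\otimes_{\eta_R,L_k}M$ is flat over $L_k$ through the left unit.*

*Proof.* By (7.1), $W\otimes_{\eta_R,L}M\cong F_k[b_{k+1},b_{k+2},\dots]$ as a $W_k$-module. By (F5) the left side is flat over $L$, hence over $L_k$. So is its summand $F_k$. ∎

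Let $\xi$ be a $G$-vector bundle of rank $m$ over $Z$, with frame bundle $\operatorname{Fr}\xi$. The global structure gives a map
$$R_{U(m)}\to MU^*_{G\times U(m)}(\operatorname{Fr}\xi)\cong MU_G^*(Z).$$
So (F4) supplies natural classes $c_i(\xi)$ satisfying the Whitney formula. Express
$$\prod_{i=1}^m(1+b_1t_i+\dots+b_kt_i^k)$$
in the elementary symmetric functions of the $t_i$, and substitute the $c_i(\xi)$. This defines a polynomial $\beta(\xi)\in MU_G^*(Z)[b_1,\dots,b_k]$ with constant term $1$. It satisfies
$$\beta(\xi\oplus\xi')=\beta(\xi)\beta(\xi'),\qquad\beta(\mathbb C)=1.$$
Let $\Theta\subset R_G[b_1,\dots,b_k]$ be the multiplicative set of the $\beta(V)$, for $G$-representations $V$.

**Lemma 7.2.** *Let $X$ be a based finite $G$-CW complex and $N=\widetilde{MU}{}_G^*(X)$. Let $L_k$ act through $\eta_R$ on*
$$N^\sharp=\Theta^{-1}N[b_1,\dots,b_k]=\Theta^{-1}(N\otimes_{L_k}W_k).$$
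*Then $N$ is a retract of $N^\sharp$ as an $L_k$-module, naturally in $X$.*

*Proof.* We apply the construction in [O, Lemma 1.6] to the Thom classes $\beta(\xi)t(\xi)$, where $t(\xi)$ is the usual Thom class.

By the definition of $MU_G$, an even class $z\in N$ is represented by a $G$-map $f\colon S^V\wedge X\to\operatorname{Th}(\gamma)$, where $\gamma$ is the tautological bundle over a Grassmannian. This means that $f^*t(\gamma)=t(V)z$. Define $\psi(z)\in N^\sharp$ by
$$f^*\big(\beta(\gamma)t(\gamma)\big)=\beta(V)\,t(V)\,\psi(z).$$

Two representatives of $z$ become homotopic after suspending by representations and composing with bundle maps. Bundle maps preserve the left side, and suspending by $V'$ multiplies both sides by $\beta(V')t(V')$. So $\psi$ is well defined and natural. It is additive, as one sees by adding representatives along a trivial coordinate of $V$. It preserves external products because $\beta$ and $t$ are multiplicative. Define it in odd degrees by suspending $X$.

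For bundles with trivial action, the $c_i$ are the Conner–Floyd classes. So on $L$ the map $\psi$ is $\eta_R$ with $b_i$ set to zero for $i>k$. Hence $\psi(az)=\eta_R(a)\psi(z)$ for $a\in L_k$. Setting all $b_i=0$ sends $\Theta$ to $1$ and defines an $L_k$-linear left inverse of $\psi$. ∎

### Proof of Theorem B

Let $M$ be Landweber exact. The ring $W_k$ is free over $L_k$ through both units. So Lemma 7.1 gives
$$N^\sharp\otimes^{\mathbb L}_{L_k}M\simeq\Theta^{-1}(N\otimes_{L_k}F_k).$$
The right side has no higher homology. As a functor of $X$, it takes cofibre sequences to exact sequences. By Lemma 7.2, both properties pass to $N\otimes^{\mathbb L}_{L_k}M$. Taking the colimit over $k$, they pass to $N\otimes_L^{\mathbb L}M$.

Up to retracts and suspension by a representation, every cofibre sequence of finite $G$-spectra comes from finite $G$-CW complexes. Thom isomorphisms, duality and passage to filtered colimits now show that $MU^G_*(-)\otimes_LM$ is a homology theory on all $G$-spectra. They also show that
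$$\operatorname{Tor}^L_{>0}(MU^G_*(X),M)=0\quad\text{for all }X.$$
For $M=E_*$, the Künneth spectral sequence of
$$(MU_G\wedge X)^G\wedge_{MU}E\simeq\big((MU_G\wedge_{MU}E)\wedge X\big)^G$$
therefore collapses to the stated isomorphism.

Conversely, suppose that $MU^G_*(-)\otimes_LM$ is a homology theory. Evaluating it on spectra coinduced from the trivial group shows that $MU_*(-)\otimes_LM$ is a homology theory. So $M$ is Landweber exact, by Theorem A for the trivial group. ∎

## References

[CGK] M. Cole, J. P. C. Greenlees, I. Kriz, *The universality of equivariant complex bordism*, Math. Z. 239 (2002).

[Com] G. Comezaña, *Calculations in complex equivariant bordism*, in J. P. May, *Equivariant homotopy and cohomology theory*, CBMS 91 (1996).

[CM] G. Comezaña, J. P. May, *A completion theorem in complex cobordism*, ibid.

[Cos] S. R. Costenoble, *The equivariant Conner–Floyd isomorphism*, Trans. Amer. Math. Soc. 304 (1987).

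[tD] T. tom Dieck, *Bordism of $G$-manifolds and integrality theorems*, Topology 9 (1970).

[F] D. Ferrand, *Descente de la platitude par un homomorphisme fini*, C. R. Acad. Sci. Paris 269 (1969).

[GM] J. P. C. Greenlees, J. P. May, *Localization and completion theorems for $MU$-module spectra*, Ann. of Math. 146 (1997).

[Ha] M. Hausmann, *Global group laws and equivariant bordism rings*, Ann. of Math. 195 (2022).

[HM] M. Hausmann, L. Meier, *Invariant prime ideals in equivariant Lazard rings*, arXiv:2309.00850.

[Ho1] M. Hovey, *Morita theory for Hopf algebroids and presheaves of groupoids*, Amer. J. Math. 124 (2002).

[Ho2] M. Hovey, *Homotopy theory of comodules over a Hopf algebroid*, Contemp. Math. 346 (2004).

[HS] M. Hovey, N. Strickland, *Comodules and Landweber exact homology theories*, Adv. Math. 192 (2005).

[K] S. Kriz, *On completion and the evenness conjecture for homotopical equivariant cobordism*, preprint.

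[L1] P. S. Landweber, *Elements of infinite filtration in complex cobordism*, Math. Scand. 30 (1972).

[L2] P. S. Landweber, *Associated prime ideals and Hopf algebras*, J. Pure Appl. Algebra 3 (1973).

[L3] P. S. Landweber, *Homological properties of comodules over $MU_*(MU)$ and $BP_*(BP)$*, Amer. J. Math. 98 (1976).

[LV] M. La Vecchia, *The completion and local cohomology theorems for complex cobordism for all compact Lie groups*, Geom. Topol. 28 (2024).

[Li] Y. Li, *An equivariant Landweber exact functor theorem for abelian compact Lie groups*, arXiv:2609.17519.

[Lö] P. Löffler, *Bordismengruppen unitärer Torusmannigfaltigkeiten*, Manuscripta Math. 12 (1974).

[O] C. Okonek, *Der Conner–Floyd-Isomorphismus für Abelsche Gruppen*, Math. Z. 179 (1982).

[S1] S. Schwede, *Global homotopy theory*, Cambridge University Press (2018).

[S2] S. Schwede, *Chern classes in equivariant bordism*, arXiv:2303.12366.

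[Si] D. Sinha, *Computations of complex equivariant bordism rings*, Amer. J. Math. 123 (2001).

[T] B. Totaro, *Torsion algebraic cycles and complex cobordism*, J. Amer. Math. Soc. 10 (1997).

[W] N. Wisdom, *Properties and examples of $A$-Landweber exact spectra*, arXiv:2401.12227.
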